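\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\ddb}{\partial_t\partial_{\bar t}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}


\begin{document}

\title{Negatively curved metrics on irregular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The projective surfaces of irregularity $q\geq 3$ which carry a Hermitian
metric of negative holomorphic sectional curvature are determined: Demailly's
inequality for curves is shown to be the only obstruction. In particular, a
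smooth surface in an abelian variety carries such a metric if and only if it is
Kobayashi hyperbolic. The same criterion is proved, in any dimension, for
families of curves with arbitrary singular fibers over a negatively curved base.
\end{abstract}

\section{Introduction}

Let $X$ be a compact complex manifold, and call $X$ {\em negatively curved} if
it carries a Hermitian metric whose Chern connection has negative holomorphic
sectional curvature. For an irreducible curve $C\subset X$ with normalization
$\nu:\tilde{C}\rightarrow X$, set
\[
\delta(C)=2g(\tilde{C})-2-\sum_{p\in\tilde{C}}(m_p-1),
\]
where $m_p$ is the multiplicity of the branch at $p$. If $X$ is negatively
curved, then
\begin{enumerate}
\item $X$ is Kobayashi hyperbolic;
\item $\delta(C)>0$ for every irreducible curve $C\subset X$.
\end{enumerate}
Kobayashi \cite{kob} asked whether the first condition is sufficient. Demailly
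\cite{dem} found the second condition and used it to give a counterexample, a
surface fibered over a curve of genus at least two with a very singular fiber.
This leaves the problem of deciding which hyperbolic manifolds are negatively
curved, and in particular whether there are further obstructions.

This article solves the problem for projective surfaces of irregularity
$q\geq 3$. {\em Such a surface is negatively curved if and only if
$\delta(C)>0$ for all $C$} (Theorem \ref{main}). Nothing is assumed about the
Chern numbers, and it is enough that $q\geq 3$ on a finite \'etale cover. It
follows that Kobayashi's original question has a positive answer for smooth
surfaces in abelian varieties. The criterion fails for simple abelian surfaces,
so the bound on $q$ cannot be lowered as stated. We do not decide whether it
holds for all surfaces of general type.

The proof treats negativity of the curvature as a linear inequality on
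$2$-jets. If the inequality has no solution, then some positive measure on the
space of $2$-jets obstructs it. The condition on $\delta$ prevents this measure
from living over a curve, while holomorphic $1$-forms force it to live on the
asymptotic directions of the Albanese image. The difficult case is that of a
surface in an abelian threefold, where there are two such directions at a
general point. There the measure is superharmonic along the asymptotic curves,
and a pole along the parabolic curve forces it to vanish. Parts of the argument
apply in any dimension. They settle the case of families of curves with
arbitrary singular fibers (Theorem \ref{fib}), and they give K\"ahler metrics
on symmetric products of curves (Theorem \ref{sym}).

The closest earlier results concern fibrations. Cheung \cite{che}, following
Grauert and Reckziegel \cite{gr}, constructed negatively curved metrics on
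fibrations without singular fibers; for K\"ahler metrics in that setting, see
To and Yeung \cite{ty} and Wan \cite{wan}. Broder and Gaussier \cite{bg}
recently treated certain genus three fibrations with one-nodal fibers by gluing
in a local model at the nodes. Our treatment of singular fibers also uses a
local model. Compact K\"ahler manifolds of general type with nonpositive
Riemannian sectional curvature are shown to be negatively curved in \cite{npc}.
For submanifolds of tori, hyperbolicity was characterized by Green \cite{gre},
and the induced metric has nonpositive holomorphic sectional curvature; the
case of symmetric products is discussed by Di Cerbo, Dranishnikov and Jauhari
\cite{ddj}. Our use of the Hahn--Banach theorem follows Sullivan \cite{sul} and
Harvey and Lawson \cite{hl}.

\section{Curvature and $2$-jets}

This section fixes notation and rewrites the curvature condition. A {\em form}
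$k$ on $X$ is a smooth field of Hermitian forms on $T_X$, not necessarily
positive, and $k(v)$ means $k(v,v)$. The Levi form of a real function $\phi$ is
written $H\phi$.

A {\em jet} is the $2$-jet of a holomorphic germ $f:(\C,0)\rightarrow X$. It is
{\em based} at $f(0)$, and in coordinates it is given by $v=f'(0)$ and
$w=f''(0)$. Unless we say otherwise, jets are nonconstant, that is,
$(v,w)\neq 0$. Jets modulo the substitutions $t\mapsto\lambda t$ form a compact
space $J$, a bundle of weighted projective spaces over $X$.

\begin{definition}
For a form $k$ and a germ $f$, set
\[
Lk(f)=\ddb\,k(f'(t))\big|_{t=0}.
\]
\end{definition}

This number depends only on the jet of $f$. It is linear in $k$, and it is
multiplied by $|\lambda|^4$ under $t\mapsto\lambda t$. Fix a positive
continuous function $\|\cdot\|$ on jets with the same homogeneity, so that
$Lk/\|\cdot\|$ is a continuous function on $J$.

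Two formulas will be used repeatedly. The first is
\begin{equation}\label{levi}
L(H\phi)(f)=\partial_t^2\partial_{\bar t}^2(\phi\circ f)(0).
\end{equation}
For the second, let $\theta$ be a holomorphic $1$-form, let $\psi$ be a real
function, and write $\theta(f'(t))=c_0+c_1t+\cdots$. Then
\begin{equation}\label{rankone}
L(\psi|\theta|^2)(f)=
\begin{cases}
\psi(f(0))\,|c_1|^2 & \text{if } c_0=0,\\
H\psi(v)\,|c_0|^2 & \text{if } c_1=0.
\end{cases}
\end{equation}

\begin{lemma}\label{lin}
We have $Lk>0$ on all jets based at $x$ if and only if $k$ is positive definite
at $x$ and has negative holomorphic sectional curvature there.
\end{lemma}

\begin{proof}
If $v=0$, then $Lk=k(w)$, so either condition makes $k$ positive definite at
$x$. Let $D$ and $\Theta$ be its Chern connection and curvature. Then
\[
Lk(f)=k(D_tf')-\Theta(v,\bar v,v,\bar v),
\]
and for given $v$ the vector $D_tf'(0)$ takes every value as $w$ varies.
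\end{proof}

In particular, a sum of negatively curved metrics is negatively curved, as is
known from \cite{gr} and \cite{wu}.

\begin{lemma}\label{add}
Let $N\subset J$ be closed. If $Lh\geq 0$ on $N$ and $Lk>0$ on
$N\cap\{Lh=0\}$, then $L(k+ch)>0$ on $N$ for large $c$.
\end{lemma}

\begin{proof}
The compact sets $N\cap\{L(k+ch)\leq 0\}$ decrease with $c$ and have empty
intersection.
\end{proof}

\begin{definition}
An {\em obstructing measure} is a nonzero positive Radon measure $\mu$ on $J$
such that $\int (Lk/\|\cdot\|)\,d\mu=0$ for every form $k$.
\end{definition}

\begin{lemma}\label{hb}
If $X$ is not negatively curved, then it has an obstructing measure.
\end{lemma}

\begin{proof}
By Lemma \ref{lin}, the linear subspace of $C^0(J)$ formed by the functions
$Lk/\|\cdot\|$ misses the open cone of positive functions. The Hahn--Banach
theorem gives a nonzero continuous functional which vanishes on the subspace
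and is nonnegative on the cone.
\end{proof}

We recall the necessary condition, \cite[\S 8]{dem}; see also \cite{div}.

\begin{theorem}[Demailly]\label{nec}
If $X$ is negatively curved, then $\delta(C)>0$ for every irreducible curve $C$.
\end{theorem}

\begin{proof}
The saturation of $T_{\tilde C}$ in $\nu^*T_X$ is a line bundle of degree
$-\delta(C)$. It inherits a smooth metric, whose curvature is negative wherever
$d\nu\neq 0$.
\end{proof}

\section{Curves and families of curves}

In this section $X$ is a compact complex manifold of any dimension. A jet
{\em lies in} a closed analytic subset $Z$ if $s\circ f=O(t^3)$ for every local
holomorphic function $s$ vanishing on $Z$. At a smooth point of $Z$, this means
that it is the jet of a germ in $Z$.

\begin{lemma}\label{thick}
Let $N\subset J$ be closed, and suppose that $Lk>0$ on the jets of $N$ which
lie in $Z$. Then there is a smooth function $\phi$ such that $L(k+H\phi)>0$ on
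all jets of $N$ which are based on $Z$.
\end{lemma}

\begin{proof}
Take a finite open cover of $X$, a subordinate partition of unity $\chi_i$, and
generators $s_{ij}$ of the ideal of $Z$ on the $i$-th open set. Put
$\rho=\sum\chi_i|s_{ij}|^2$. For a jet based at $x\in Z$, write
$s_{ij}\circ f=a_{ij}t+b_{ij}t^2+\cdots$. By (\ref{levi}),
\[
L(H(\rho^2))=4\Big(\sum\chi_i(x)|a_{ij}|^2\Big)^2\geq 0.
\]
If this vanishes, then $v$ annihilates the ideal of $Z$ at $x$. All the
$a_{ij}$ are then zero, and
\[
L(H\rho)=4\sum\chi_i(x)|b_{ij}|^2\geq 0.
\]
If this vanishes as well, the jet lies in $Z$. Two applications of Lemma
\ref{add} show that $\phi=c_1\rho+c_2\rho^2$ works for $c_2\gg c_1\gg 0$.
\end{proof}

\begin{proposition}\label{curve}
Let $Z\subset X$ be a closed analytic subset of dimension at most one, and
suppose that $\delta(C)>0$ for every one-dimensional component $C$. Then some
form $k$ satisfies $Lk>0$ on all jets based on $Z$.
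\end{proposition}

\begin{proof}
Let $\Sigma$ be the finite set of singular and isolated points of $Z$. In
coordinates $z$ centered at a point of $\Sigma$, put $\beta=H(|z|^2+|z|^4)$. At
the center $L\beta=|w|^2+4|v|^4$, so $\beta$ is a negatively curved metric on a
neighborhood of $\Sigma$.

Let $C$ be a one-dimensional component. For $p\in\nu^{-1}(\Sigma)$ put
$a_p=m_p-1+\epsilon$, where $\epsilon>0$ is so small that
$2g(\tilde C)-2>\sum a_p$. Choose a smooth metric $\gamma_0$ on $\tilde C$ and
a metric on each $\mathcal{O}(p)$, with canonical section $s_p$. Consider
\[
\gamma=e^{\phi}\prod_p\|s_p\|^{2a_p}\,\gamma_0,
\]
and write $\gamma=e^u|d\zeta|^2$ in a local coordinate $\zeta$. Away from the
points $p$, the form $\frac{i}{2\pi}\partial\bar\partial u$ agrees with a smooth
form on $\tilde C$ of integral $2g(\tilde C)-2-\sum a_p>0$. We can therefore
choose the smooth function $\phi$ so that $u$ is strictly subharmonic there.

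On a small closed disk centered at $p$, write $\nu^*\beta=e^{u'}|d\zeta|^2$.
By Lemma \ref{lin}, $u'$ is strictly subharmonic away from $p$, and
\[
u-u'=2\epsilon\log|\zeta|+O(1).
\]
Choose a constant $c>0$, the same for all components and all $p$, so small that
$u>u'+\log c+1$ near the boundary of each disk. Near $p$ we have
$u<u'+\log c-1$. Let $\vartheta$ be a smooth convex function with
$\vartheta(s)=|s|$ for $|s|\geq 1$, and replace $u$ on the disk by the
regularized maximum
\[
\tfrac12\big(u+u'+\log c+\vartheta(u-u'-\log c)\big).
\]
This is strictly subharmonic, since $|\vartheta'|\leq 1$ and
$\vartheta''\geq 0$.

We obtain a smooth metric of negative curvature on $Z\setminus\Sigma$ which is
induced by $c\beta$ near $\Sigma$. A partition of unity extends it to a form
$k$ on $X$ equal to $c\beta$ near $\Sigma$. Then $Lk>0$ on all jets lying in
$Z$, and Lemma \ref{thick} applies with $N=J$.
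\end{proof}

\begin{theorem}\label{fib}
Let $\pi:X\rightarrow Y$ be a holomorphic map of compact complex manifolds
whose fibers have dimension at most one. Suppose that $Y$ is negatively curved.
Then $X$ is negatively curved if and only if $\delta(C)>0$ for every
irreducible curve $C$ contracted by $\pi$.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{nec}. Conversely, for each $y\in Y$, Proposition
\ref{curve} gives a form $k_y$ with $Lk_y>0$ on jets based on $\pi^{-1}(y)$. By
properness this remains true over a neighborhood of $y$. Take a finite
partition of unity $\chi_y$ subordinate to these neighborhoods, and put
$k=\sum(\chi_y\circ\pi)k_y$.

Let $h$ be the pullback of a negatively curved metric on $Y$. Then $Lh\geq 0$,
with equality exactly when $\pi\circ f$ has constant $2$-jet. For such $f$, the
functions $\chi_y(\pi(f(t)))$ are constant up to $O(|t|^3)$, so
\[
Lk(f)=\sum\chi_y(\pi(f(0)))\,Lk_y(f)>0.
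\]
Lemmas \ref{add} and \ref{lin} finish the proof.
\end{proof}

\begin{example}
Let a surface $X$ be fibered over a curve of genus at least two. If all fibers
are nodal, then $X$ is negatively curved exactly when every component of every
fiber has geometric genus at least two, that is, exactly when $X$ is
hyperbolic. On the other hand, consider a component of geometric genus $g$
whose only singularity is $x^a=y^b$, with $a<b$ coprime. It is an obstruction
if $a\geq 2g-1$, as in Demailly's examples, and it causes no obstruction if
$a\leq 2g-2$.
\end{example}

\section{Irregular surfaces}

Until Section \ref{mainsec}, $X$ is a smooth projective surface with $q\geq 3$
which has no nonconstant map to a curve of genus at least two. Its Albanese map
$\alpha$ is then generically finite. Locally we regard $\alpha$ as a map to
$\C^q$. Let $h$ be the pullback of a flat metric, so that
\[
Lh(f)=|(\alpha\circ f)''(0)|^2.
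\]
Call a jet {\em straight} if this vanishes. Every obstructing measure is
supported on straight jets.

\subsection{Asymptotic directions}

Where $\alpha$ is an immersion, it has a second fundamental form
$\mathrm{II}$ with values in $\C^q/d\alpha(T_X)$. A nonzero vector $v$ is
{\em asymptotic} if $\mathrm{II}(v,v)=0$. At such points the velocity of a
straight jet is asymptotic, and each asymptotic vector is the velocity of
exactly one straight jet.

\begin{lemma}\label{nolines}
No nonempty open subset of $X$ is covered by germs of curves which $\alpha$
maps onto pieces of straight lines.
\end{lemma}

\begin{proof}
Put $S=\alpha(X)$. The Zariski closure of a piece of a line in $S$ is a
translate of a nonzero abelian subvariety $E$. Since $S$ generates the Albanese
variety and $q\geq 3$, $E$ is an elliptic curve. There are countably many such
$E$, and each set $\{s: s+E\subset S\}$ is Zariski closed. If the lemma fails,
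Baire's theorem gives $S+E=S$ for some $E$. Then $S/E$ is a curve generating an
abelian variety of dimension $q-1\geq 2$. Its normalization has genus at least
two and is dominated by $X$, a contradiction.
\end{proof}

In particular $\mathrm{II}$ is not identically zero. Hence there is a dense
Zariski open set $U$, on which $\alpha$ is an immersion, over which the
asymptotic directions form an \'etale cover of degree $0$, $1$ or $2$.

Let $v$ be a local holomorphic asymptotic vector field on $U$, and let $u$ be a
first integral of $v$ with $du\neq 0$. Put
\[
a(v)=(u\circ f)''(0),
\]
where $f$ is the straight jet with velocity $v$. This vanishes exactly when the
straight jet lies in the integral curve of $v$, that is, when the image of that
curve has an inflection. The condition is algebraic, and by Lemma \ref{nolines}
it holds on no open set. After shrinking $U$, we may assume that $a(v)$ never
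vanishes.

\begin{proposition}\label{nomass}
An obstructing measure $\mu$ gives no mass to the jets based on $U$.
\end{proposition}

If there are no asymptotic directions on $U$, there is nothing to prove. If
there is one, take $k=\psi|du|^2$ with $\psi\geq 0$ supported in a chart. By
(\ref{rankone}), $Lk=\psi|a(v)|^2$ on straight jets, so $\mu$ vanishes over
$\{\psi>0\}$. The case of two directions occupies the next two subsections.

\subsection{Two asymptotic directions}

Choose local coordinates $(u_1,u_2)$ whose coordinate vector fields are
asymptotic. With subscripts on $\alpha$ denoting derivatives,
\begin{equation}\label{asym}
\alpha_{11}+b_1\alpha_1+a_1\alpha_2=0,\qquad
\alpha_{22}+a_2\alpha_1+b_2\alpha_2=0
\end{equation}
for holomorphic functions $a_i$, $b_i$. The straight jet with velocity
$\partial_1$ has $u_1''=b_1$ and $u_2''=a_1$, and symmetrically for
$\partial_2$.

The vectors $\alpha_1,\alpha_2,\alpha_{12}$ are independent because
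$\mathrm{II}\neq 0$. By (\ref{asym}) their span is stable under
differentiation, hence constant. Therefore $q=3$; this is a classical
observation of C.~Segre. Let $e$ be a local square root of
$\det(\alpha_1,\alpha_2,\alpha_{12})$, the coefficient of the Blaschke metric.
Differentiating the determinant and using (\ref{asym}) gives
\begin{equation}\label{blaschke}
\partial_ie+b_ie=0\qquad(i=1,2).
\end{equation}

Let $\xi_i$ be any nowhere zero holomorphic multiple of $\partial_i$, and let
$j_i$ be the straight jet with velocity $\xi_i$. Over the chart, $\mu$ is
carried by the sections $j_1$ and $j_2$ of $J$. So there are positive Radon
measures $\mu_1,\mu_2$ on the chart with
\[
0=\int\frac{Lk}{\|\cdot\|}\,d\mu=\int Lk(j_1)\,d\mu_1+\int Lk(j_2)\,d\mu_2
\]
for all forms $k$ supported in it; $\mu_i$ is the part of $\mu$ on $j_i$,
divided by $\|j_i\|$. Put
\[
\omega_i=|e\,du_i(\xi_i)|^2\mu_i,\qquad
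\kappa_i=\frac{a(\xi_i)}{du_i(\xi_i)},
\]
where $a(\xi_1)$ is computed with the first integral $u_2$, and $a(\xi_2)$ with
$u_1$. The functions $\kappa_i$ have no zeros.

Now take $k=\psi|e\,du_1|^2$ and use (\ref{rankone}). Along $j_1$ we have
$c_1=0$, by (\ref{blaschke}). Along $j_2$ we have $c_0=0$ and
$c_1=e\,a(\xi_2)$. Together with the symmetric computation, this gives
\begin{equation}\label{system}
\begin{split}
\int H\psi(\xi_1)\,d\omega_1&=-\int\psi\,|\kappa_2|^2\,d\omega_2,\\
\int H\psi(\xi_2)\,d\omega_2&=-\int\psi\,|\kappa_1|^2\,d\omega_1
\end{split}
\end{equation}
for all smooth compactly supported $\psi$. These identities are local, and
$|e|$ is single valued. They therefore hold, for the pulled back measures, on
any surface locally biholomorphic over $U$ on which $u_i$ and $\xi_i$ are
defined.

\begin{lemma}\label{spread}
If $\mu$ vanishes over a nonempty open subset of $U$, then it vanishes over $U$.
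\end{lemma}

\begin{proof}
Since $U$ is connected, it is enough to prove this with $U$ replaced by a
bidisk $D_1\times D_2$ in the coordinates $(u_1,u_2)$. Take $\xi_i=\partial_i$,
and suppose that $\mu$ vanishes over a smaller bidisk $D_1'\times D_2'$.

Let $\chi(u_2)\geq 0$ be supported in $D_2'$, and let $M$ be the pushforward of
$\chi\omega_1$ to $D_1$. The first identity in (\ref{system}), applied to
$\psi=\phi(u_1)\chi(u_2)$, shows that $M$ is a nonnegative superharmonic
distribution. It vanishes on $D_1'$, so it is zero by the minimum principle.
Thus $\omega_1=0$ on $D_1\times D_2'$, and the same identity gives $\omega_2=0$
there. Now repeat the argument with the indices exchanged.
\end{proof}

\subsection{The parabolic curve}

It remains to find one open set over which $\mu$ vanishes. We look for it near
a curve on which the Gaussian curvature of $\alpha(X)$ vanishes. The image of
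this curve may be contained in the singular locus of $\alpha(X)$, so the local
computation is made on the dual surface.

\begin{lemma}\label{model}
There is a bidisk $\Delta$ with coordinates $(x,y)$, and a locally
biholomorphic map from $\Omega=\Delta\setminus\{x=0\}$ to $U$, with the
following properties.
\begin{enumerate}
\item The asymptotic directions on $\Omega$ are spanned by vector fields
$\xi_1,\xi_2$ which are holomorphic on $\Delta$ and satisfy $dx(\xi_i)=1$.
\item The fields $\xi_1$ and $\xi_2$ have first integrals $u_2$ and $u_1$,
respectively, which are holomorphic on $\Delta$ and equal to $y$ on $\{x=0\}$.
\item For some $c>0$ we have $|\kappa_2|\geq c/|x|$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha=(z_1,z_2,z_3)$. The forms $dz_i\wedge dz_j$ define the Gauss map,
which is generically finite because $\mathrm{II}$ is nondegenerate on $U$.
After blowing up points outside $U$, it becomes a morphism
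$\gamma:X'\rightarrow\Pro^2$. Let $\ell$ be the pullback of a line, $F$ the
fixed divisor of the net of $2$-forms, and $P$ the ramification divisor of
$\gamma$. Then
\[
K_{X'}\sim\ell+F\sim-3\ell+P,
\]
so $(P-F).\ell=4\ell^2>0$. Since $\ell$ is nef, some irreducible curve $R$
which is not contracted by $\gamma$ has positive coefficient in $P-F$.

We work near a general point of $R$, and we move this point and shrink its
neighborhood finitely many times below. After a linear change of the $z_i$,
\[
dz_3=p_1\,dz_1+p_2\,dz_2
\]
with $p_1,p_2$ holomorphic and $dp_2|_R\neq 0$. Here $(p_1,p_2)$ is the Gauss
map. By the choice of $R$, the function
\[
Q=\frac{dz_1\wedge dz_2}{dp_1\wedge dp_2}
\]
has a pole along $R$. There are coordinates $(x,y)$ with $R=\{x=0\}$ and
\[
p_2=y+\text{const},\qquad p_1=\varphi(y)+x^N
\]
for some holomorphic $\varphi$ and some $N\geq 1$. We may assume that
$\{x\neq 0\}$ lies in $U$. We write $f_1\asymp f_2$ if $f_1/f_2$ is holomorphic
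and nowhere zero on the whole neighborhood.

{\em The asymptotic fields.} The second fundamental form is proportional to the
symmetric form
\[
g(V,W)=dp_1(V)\,dz_1(W)+dp_2(V)\,dz_2(W).
\]
Use the frame
\[
n=\frac{\partial}{\partial p_1}=\frac{1}{Nx^{N-1}}\,\partial_x,\qquad
\tau=\partial_y=\frac{\partial}{\partial p_2}+\varphi'(y)\,n,
\]
in which $\det g=Q$. The entries $g(n,\tau)=\partial_yz_1$ and
$g(\tau,\tau)=\varphi'\partial_yz_1+\partial_yz_2$ are holomorphic. So
$A=g(n,n)=n(z_1)$ has a pole, of order at most $N-1$. Put
\[
\sigma=\tau-\frac{g(n,\tau)}{A}\,n,\qquad
B=g(\sigma,\sigma)=g(\tau,\tau)-\frac{g(n,\tau)^2}{A}.
\]
Then $g(n,\sigma)=0$, $B$ is holomorphic, and $AB=Q$. Hence
\[
A\asymp x^{-r},\qquad B\asymp x^s,\qquad 0\leq s<r<N.
\]
Pulling back by $x\mapsto x^2$ doubles $r$, $s$ and $N$, so we may assume that
$r+s$ is even. Choose $\lambda\asymp x^{(r+s)/2}$ with $\lambda^2=-B/A$. The
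asymptotic directions are spanned by
\[
v_1=\sigma+\lambda n,\qquad v_2=\sigma-\lambda n.
\]

Put $\eta=Nx^{N-1}/\lambda$. Since $(r+s)/2<r\leq N-1$, the function $\eta$ is
holomorphic and vanishes on $R$, and $g(n,\tau)/A=O(x\lambda)$. Therefore
$dy(v_i)=1$ and $dx(v_i)=\pm\eta^{-1}(1+O(x))$, with the upper sign for $i=1$.
The fields
\[
\xi_i=\frac{v_i}{dx(v_i)}=\partial_x\pm\eta\,(1+O(x))\,\partial_y
\]
satisfy (1). They are transverse to $R$, so they have first integrals as in
(2). From $\xi_1-\xi_2=2\eta(1+O(x))\partial_y$ we get
\begin{equation}\label{orders}
du_i(\xi_i)\asymp\eta,\qquad du_i(v_i)\asymp 1,\qquad
\kappa_i\asymp\eta\,a(v_i),
\end{equation}
the last relation because $a(v)$ is quadratic in $v$.

{\em The pole.} On $\Omega$, let $\nabla$ be the flat connection for which
$dz_1,dz_2$ are parallel, and $\nabla^*$ the one for which $dp_1,dp_2$ are
parallel. They satisfy
\[
Z\big(g(V,W)\big)=g(\nabla^*_ZV,W)+g(V,\nabla_ZW).
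\]
In the coordinates $(p_1,p_2)$, the form $g$ is the Hessian of
$p_1z_1+p_2z_2-z_3$. Hence $T=\nabla^*g$ is a symmetric trilinear form. Put
$T_i=T(v_i,v_i,v_i)$. Since $g(v_i,v_i)=0$,
\[
T_i=-2g(\nabla^*_{v_i}v_i,v_i)=2g(v_i,\nabla_{v_i}v_i).
\]
Straight jets are jets of $\nabla$-geodesics, so
$a(v_1)=-du_2(\nabla_{v_1}v_1)$. The covectors $g(v_1,\cdot)$ and $du_2$ both
annihilate $v_1$, and $g(v_1,v_2)=2B$. Thus
$T_1=-4B\,a(v_1)/du_2(v_2)$, and likewise for $T_2$. By (\ref{orders}),
\begin{equation}\label{kappa}
\kappa_i\asymp\eta\,T_i/B.
\end{equation}

The field $n$ is $\nabla^*$-parallel, and $\nabla^*_n\sigma$ is a multiple of
$n$, hence orthogonal to $\sigma$. It follows that $T(n,n,n)=n(A)$ and
$T(n,\sigma,\sigma)=n(B)$. Therefore
\begin{align*}
T_1-T_2&=6\lambda\,n(B)+2\lambda^3\,n(A)\\
&=2\lambda B\left(3\,\frac{n(B)}{B}-\frac{n(A)}{A}\right)
=\frac{2B}{x\eta}\,\big(3s+r+O(x)\big).
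\end{align*}
Since $3s+r>0$, the meromorphic functions $x\eta T_1/B$ and $x\eta T_2/B$
cannot both vanish along $R$. Near a general point of $R$, one of them is
bounded away from zero. After exchanging the indices if necessary,
(\ref{kappa}) gives (3).
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{nomass}]
We apply (\ref{system}) on the surface $\Omega$ of Lemma \ref{model}. Fix a
small $\rho>0$. Choose cutoff functions $\chi_1,\chi_2:\C\rightarrow[0,1]$ such
that $\chi_1(0)=1$, $\chi_1$ is supported in $\{|u|<\rho\}$, and $\chi_2$ is
supported in $\{|u|<3\rho\}$ and equals $1$ on $\{|u|\leq 2\rho\}$. Restrict
$x$ to a disk $D$ so small that the supports of $\chi_1(u_1)$ and $\chi_2(u_2)$
are proper over $D$ and $\chi_1(u_1)\leq\chi_2(u_2)$. This is possible because
$u_1=u_2=y$ on $\{x=0\}$.

Define positive measures on $D\setminus\{0\}$ by
\[
M_1=x_*\big(\chi_2(u_2)\,\omega_1\big),\qquad
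M_2=x_*\big(\chi_1(u_1)\,\omega_2\big).
\]
For $\psi=\phi(x)\chi_2(u_2)$ we have
$H\psi(\xi_1)=\phi_{x\bar x}\,\chi_2(u_2)$, and symmetrically for $\xi_2$. So
(\ref{system}) and Lemma \ref{model}(3) give
\[
\partial_x\partial_{\bar x}M_1\leq-\frac{c^2}{|x|^2}\,M_2,\qquad
\partial_x\partial_{\bar x}M_2\leq 0
\]
in the sense of distributions. Thus $M_1$ and $M_2$ are given by nonnegative
superharmonic functions. Being bounded below, they extend to superharmonic
functions on $D$ \cite[Chapter 3]{ran}.

If $M_2$ is not zero, then it has a positive lower bound near $0$, by the
minimum principle and lower semicontinuity. Since $|x|^{-2}$ is not integrable
at $0$, the Riesz measure of $M_1$ would not be locally finite on $D$, which is
impossible. Hence $\omega_2=0$ on a nonempty open set. The second identity in
(\ref{system}) gives $\omega_1=0$ on the same set, and Lemma \ref{spread}
completes the proof.
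\end{proof}

\subsection{The main theorem}\label{mainsec}

\begin{theorem}\label{main}
Let $X$ be a smooth projective surface which has a connected finite \'etale
cover of irregularity at least three. Then $X$ carries a Hermitian metric of
negative holomorphic sectional curvature if and only if $\delta(C)>0$ for every
irreducible curve $C\subset X$.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{nec}. For the converse, we may take the cover to be
Galois. The hypothesis on curves passes to the cover, since $\delta$ is
multiplied by the degree of the induced \'etale map of normalizations. A
negatively curved metric on the cover can be summed over the Galois group, by
Lemma \ref{lin}, and then descends. So we may assume that $q(X)\geq 3$.

If $X$ maps onto a curve of genus at least two, apply Theorem \ref{fib}.
Otherwise, suppose that $X$ is not negatively curved, and let $\mu$ be the
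obstructing measure of Lemma \ref{hb}. By Proposition \ref{nomass}, $\mu$ is
carried by the jets based on $Z=X\setminus U$, which has dimension at most one.
Proposition \ref{curve} gives a form $k$ with $Lk>0$ on these jets. Then
$\int (Lk/\|\cdot\|)\,d\mu>0$, a contradiction.
\end{proof}

\begin{remark}\label{gauss}
Few curves need to be tested. If $\alpha$ is nonconstant on $C$, then the Gauss
map $\tilde C\rightarrow\Pro^{q-1}$ of $\alpha\circ\nu$ has degree
$2g(\tilde C)-2-\sum(m_p'-1)$, where $m_p'\geq m_p$ is the multiplicity of
$\alpha\circ\nu$ at $p$. So $\delta(C)>0$ unless $\alpha(C)$ is a point or a
translate of an elliptic curve. In particular, every curve on a simple abelian
surface has $\delta(C)>0$. Such a surface is not hyperbolic, so ``three''
cannot be replaced by ``two'' in Theorem \ref{main}.
\end{remark}

\begin{corollary}\label{tori}
Let $X$ be a smooth projective surface which admits an immersion into an
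abelian variety. The following are equivalent:
\begin{enumerate}
\item $X$ is negatively curved;
\item $X$ is Kobayashi hyperbolic;
\item $X$ is not an abelian surface and contains no smooth elliptic curve.
\end{enumerate}
\end{corollary}

\begin{proof}
Only the implication from (3) to (1) needs proof. The Albanese map is an
immersion, and $q\geq 3$ because $X$ is not abelian. No curve is contracted,
and a curve mapping onto an elliptic curve is unramified over it, hence
smooth and elliptic. Apply Remark \ref{gauss} and Theorem \ref{main}.
\end{proof}

\begin{example}
Every smooth surface in a simple abelian threefold is negatively curved,
although the holomorphic sectional curvature of the induced metric vanishes in
some direction at every point. By Theorem \ref{fib}, the same holds for every
smooth surface finite over one of these.
\end{example}

\section{K\"ahler metrics and symmetric products}

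The metrics obtained so far are Hermitian. When straight jets are scarce, Lemma
\ref{thick} suffices for the construction, and the result is K\"ahler. Straight
jets are defined as before in any dimension.

\begin{lemma}\label{kahler}
Let $X$ be a compact complex manifold immersed in a complex torus. Suppose
there are closed analytic subsets
$\emptyset=Z_0\subset Z_1\subset\cdots\subset Z_n=X$ such that every straight
jet lying in $Z_i$ is based on $Z_{i-1}$. Then $X$ carries a K\"ahler metric of
negative holomorphic sectional curvature.
\end{lemma}

\begin{proof}
Let $N$ be the set of straight jets. Starting from $\phi_0=0$, Lemma
\ref{thick} gives inductively functions $\phi_i$ with $L(H\phi_i)>0$ on the
jets of $N$ based on $Z_i$. If $h$ is the induced metric, then
$L(H\phi_n+ch)>0$ on $J$ for large $c$, by Lemma \ref{add}. This form is
closed, and Lemma \ref{lin} applies.
\end{proof}

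\begin{theorem}\label{sym}
Let $C$ be a smooth projective curve of genus $g\geq 3$.
\begin{enumerate}
\item The symmetric square $C^{(2)}$ is negatively curved if and only if $C$ is
neither hyperelliptic nor bielliptic. In that case the metric may be taken to
be K\"ahler if $g\geq 4$.
\item If the gonality of $C$ exceeds $2d$, then $C^{(d)}$ carries a K\"ahler
metric of negative holomorphic sectional curvature.
\end{enumerate}
\end{theorem}

\begin{proof}
The Abel--Jacobi map embeds $C^{(d)}$ when $d$ is less than the gonality.
Consider the divisors $\sum m_ip_i$ with distinct points $p_i$ and fixed
multiplicities $m_i$. Let $\Phi$ be the derivative of the Abel--Jacobi map of
$C$ in local coordinates. A jet of such divisors is straight when
\[
\sum m_i\big(p_i''\,\Phi(p_i)+(p_i')^2\,\Phi'(p_i)\big)=0.
\]
This is a nontrivial relation among the $\Phi(p_i)$ and $\Phi'(p_i)$, so by
Riemann--Roch it forces $h^0(2\sum p_i)\geq 2$.

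For (2), let $Z_i\subset C^{(d)}$ consist of the divisors supported on at most
$i$ points. Near a point of $Z_i\setminus Z_{i-1}$, the set $Z_i$ is smooth and
consists of divisors with fixed multiplicities. By the assumption on the
gonality, no straight jet based there lies in $Z_i$. Lemma \ref{kahler}
applies.

For (1), a hyperelliptic or bielliptic involution gives a rational or elliptic
curve in $C^{(2)}$. If there is no such involution, then $C^{(2)}$ contains no
elliptic curve, by a theorem of Harris and Silverman \cite{hs}, and Corollary
\ref{tori} applies.

Suppose in addition that $g\geq 4$. Then $h^0(2p_1+2p_2)=1$ for general
$p_1,p_2$, so all straight jets are based on a closed algebraic subset $Z_2$ of
dimension at most one. No component of $Z_2$ is an elliptic curve, so the
singular points, isolated points and inflection points of $Z_2$ in the Jacobian
form a finite set $Z_1$. Lemma \ref{kahler} applies to
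$\emptyset\subset Z_1\subset Z_2\subset C^{(2)}$.
\end{proof}

\end{document}
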